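# The Julia set of the Jouanolou foliation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every degree $d\ge2$, the Julia set of the Jouanolou foliation is transversely a Cantor set and has Lebesgue measure zero, as conjectured by Alvarez and Deroin. The same holds for every topologically conjugate foliation, hence on an open set of foliations of each degree. We show that the holonomy on the Julia set is generated by an explicit subshift of finite type, and that every leaf accumulates on the whole Julia set. We also identify the Fatou quotient curve and prove a local Torelli theorem: this curve determines the foliation.

## 1. Introduction

Fix $d\ge 2$ and put
$$n=d+1,\qquad N=d^2+d+1,\qquad g=d(d+1)/2 .$$
The Jouanolou foliation $\mathcal J_d$ of $\mathbb P^2$ is induced by
$$V=y^d\partial_x+z^d\partial_y+x^d\partial_z .$$
Its singular set $S=\{[1:\zeta:\zeta^{-d}]:\zeta^N=1\}$ consists of $N$ hyperbolic points, and it has no invariant algebraic curve [J]. Write $F$ for its Fatou set and $J=\mathbb P^2\setminus F$ for its Julia set.

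### Previous results

Alvarez and Deroin [AD] proved that $\mathcal J_2$ is structurally stable and that $F$ is a disc bundle over the Klein quartic. Gehlawat [G] proved structural stability in every degree. He showed that $F$ is a disc bundle over some curve $B$ of genus $g$, and that $J$ has no transversely isolated points.

Camacho and de Figueiredo [CF] excluded exceptional minimal sets for $d\le5$. Corrêa and Reis [CR] did so for all $d$, proving that every leaf closure contains at least $\max\{1,3\lfloor (d+1)/2\rfloor-3\}$ singular points.

Alvarez and Deroin conjectured that $J$ is transversely a Cantor set of measure zero; see [AD, §1] for $d=2$, and [De, Conjecture 4.2] and [G, Problem 10.1] for all $d$. To our knowledge, it was not known in any degree that $J$ has empty interior. They also conjectured that the Fatou quotient defines a covering from the stability component of $\mathcal J_2$ to the moduli space of curves of genus three.

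### New results

**Theorem A.** *Let $\Theta$ be a homeomorphism of $\mathbb P^2$ carrying $\mathcal J_d$ to a holomorphic foliation $\mathcal F$, and put $J(\mathcal F)=\Theta(J)$.*

1. *There is $\delta\in(0,2)$ such that, near each of its regular points, $J(\mathcal F)$ is the product of a plaque and a Cantor set of Hausdorff dimension $\delta$. In particular, $J(\mathcal F)$ has Lebesgue measure zero.*
2. *Every leaf $L$ of $\mathcal F$ satisfies $\overline L=L\cup J(\mathcal F)$. In particular, every leaf accumulates at all $N$ singular points.*
3. *Every $\mathcal F$ close to $\mathcal J_d$ is of this form, and $J(\mathcal F)$ is then its Julia set.*

Let $\Delta=\{xyz=0\}$ and $\hat\Lambda=J\cap\Delta$. Every leaf in $J$ meets $\Delta$ transversely (Lemma 1), so the next theorem describes all the dynamics on $J$.

**Theorem B.** *There is a holonomy map $\hat f$, defined near $\hat\Lambda$ in $\Delta$ and uniformly expanding on $\hat\Lambda$, with the following properties.*

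1. *On $\hat\Lambda$, it is topologically conjugate to the irreducible subshift of finite type on $\mathbb Z/3\times\mathbb Z/N\times\{1,\dots,d\}^{\mathbb N}$ given by*
$$(i,\ j,\ k_0k_1k_2\dots)\longmapsto(i+1,\ j_0-nj-k_0,\ k_1k_2\dots),\qquad j_0=n(N+1)/2 .$$
2. *Every holonomy germ between points of $\hat\Lambda$ is a branch of some $\hat f^{-m'}\circ\hat f^{m}$. Hence the leaves in $J$ correspond bijectively to the grand orbits of $\hat f|_{\hat\Lambda}$.*
3. *The leaves with nontrivial holonomy correspond bijectively to the cycles of $\hat f|_{\hat\Lambda}$. The map $\hat f^{3m}$ has exactly $3(d^{3m}+d^2+d)$ fixed points in $\hat\Lambda$.*

**Theorem C.**

1. *The Fatou quotient $B$ is isomorphic to the smooth plane curve $x^{d+1}y+y^{d+1}z+z^{d+1}x=0$.*
2. *Near $\mathcal J_d$, the marked Fatou quotient defines a holomorphic map $\operatorname{Per}$ to the Teichmüller space $\mathcal T_g$, constant on local $\mathrm{PGL}_3(\mathbb C)$-orbits. On a small slice transverse to the orbit of $\mathcal J_d$, it is an embedding of codimension $(d-2)(d-3)/2$.*

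Part 1 determines the conformal type asked for in [G, Problem 10.2]. For $d=2,3$, part 2 says that $\operatorname{Per}$ is a local isomorphism on the slice. This is the local form of the covering conjecture at $\mathcal J_2$; we do not prove the global form.

The main idea is to follow the leaves inside the real hypersurface $y^{d+1}/(xz^d)<0$. There the foliation becomes a real differential equation that preserves the upper half-plane. This gives holonomy maps that are univalent on an entire slit plane. The cyclic symmetry forces a functional equation between them, from which we obtain an exact Markov partition.

## 2. The Fatou quotient

### 2.1. Results used

We use the following facts from [G, Theorems 1.1 and 6.1, Proposition 6.3, and §7, in particular (7.2)–(7.4), (7.6), (7.7)]. For $d=2$ they are due to [AD].

There is a positive homogeneous function $H$ on $\mathbb C^3\setminus\{0\}$, which is a smooth symmetric function of $|x|^2,|y|^2,|z|^2$ with positive partial derivatives $H_1,H_2,H_3$, such that the following hold.

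* **(I1)** The set $B=\{V(H)=0\}\subset\mathbb P^2\setminus S$ is a smooth closed connected surface of genus $g$, transverse to the foliation. Its saturation is $F$. Each leaf in $F$ is a disc meeting $B$ exactly once. The projection $\Pi:F\to B$ is a holomorphic submersion for the transverse complex structure on $B$.
* **(I2)** There is a smooth flow $\Phi^t$ along the leaves, for which the points of $S$ are sources and $F$ is the basin of $B$. There are a compact neighbourhood $U_B\subset F$ of $B$, a metric on the normal bundle $\mathcal N$, and $\kappa>0$, such that holonomy along an orbit segment of duration $t$ avoiding $U_B$ expands by at least $e^{\kappa t}$.
* **(I3)** Every foliation close to $\mathcal J_d$ is topologically conjugate to it, and satisfies (I1) with a surface $C^1$-close to $B$.

Write $(z_1,z_2,z_3)=(x,y,z)$, with indices modulo 3. Then
$$V(H)=\sum_i H_i\,\bar z_iz_{i+1}^d=\sum_i\lambda_iu_i,\qquad \lambda_i=|z_i|^2H_i,\quad u_i=z_{i+1}^d/z_i. \tag{2.1}$$
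Thus $B$ contains the coordinate points $e_1,e_2,e_3$.

The foliation and $B$ are invariant under complex conjugation, under $\sigma[x:y:z]=[z:x:y]$, and under
$$\Gamma=\{\operatorname{diag}(1,\zeta,\zeta^{-d}):\zeta^N=1\}.$$
Hence $\Pi$ commutes with these maps. Both $\sigma$ and conjugation normalize $\Gamma$.

Put $\ell_i=\{z_i=0\}$ and
$$\xi_1=(-1)^dy/z,\qquad \xi_2=(-1)^dz/x,\qquad \xi_3=(-1)^dx/y,\qquad P_i=\xi_i^N .$$
Since $d$ and $n$ are prime to $N$, the function $P_i$ identifies $\ell_i/\Gamma$ with $\hat{\mathbb C}$. Also $\xi_{i+1}\circ\sigma=\xi_i$.

**Lemma 1.** *The line $\ell_1$ is transverse to the foliation except at $e_3\in F$, where it meets the leaf with multiplicity $n$. Every leaf in $J$ meets $\ell_1$.*

*Proof.* We have $V(x)=y^d$. Along the leaf through $e_3$ we have $y=t+\cdots$ and $x=t^n/n+\cdots$. This proves the first claim.

A leaf whose closure misses $\ell_1$ would be a bounded orbit of a polynomial vector field on $\mathbb C^2$. Such an orbit is defined for all complex time, so it is constant by Liouville's theorem. Therefore a leaf in $J$ accumulates at a point of $J\cap\ell_1$, and by transversality it meets $\ell_1$. ∎

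### 2.2. Proof of Theorem C(1)

At $e_1,e_2,e_3$, transverse coordinates are $y/x$, $z/y$, $x/z$ respectively. So $\Gamma$ acts on the tangent lines of $B$ at these fixed points by the faithful characters $\zeta,\zeta^{-n},\zeta^{d}$.

Since $2g-2=N-3$, the Riemann–Hurwitz formula shows that $Y=B/\Gamma$ is a sphere and that there is no further ramification. A cyclic cover of the sphere ramified only over three points, and totally over each, is determined by these characters, because they determine the local monodromies.

The smooth curve $x^ny+y^nz+z^nx=0$ also has genus $g$ and is $\Gamma$-invariant. Local coordinates on it at $e_1,e_2,e_3$ are $z/x$, $x/y$, $y/z$, with characters $\zeta^{-d},\zeta^{-1},\zeta^{n}$. These are the previous characters composed with the automorphism $\zeta\mapsto\zeta^{-d}$ of $\Gamma$. The two curves are therefore isomorphic. ∎

### 2.3. A triangulation

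The map $\sigma$ induces an automorphism $\rho$ of $Y$ of order three, permuting the points $[e_i]$. Conjugation induces the reflection in the circle through these points. This circle divides $Y$ into three vertices, three open edges and two open faces. The map $\rho$ preserves each face and permutes the edges cyclically.

Put
$$\Omega=P_1(\ell_1\cap F),\qquad \Lambda=\hat{\mathbb C}\setminus\Omega .$$
Then $\Pi$ induces a holomorphic map $\tau:\Omega\to Y$, commuting with conjugation, such that
$$[\Pi(p)]=\rho^{\,i-1}\tau(P_i(p))\qquad(p\in\ell_i\cap F). \tag{2.2}$$
We have $\tau(0)=[e_3]$ and $\tau(\infty)=[e_2]$. By Lemma 1, the local degrees at these points are $n$ and $1$ respectively, and all critical values of $\tau$ are vertices.

**Lemma 2.** *The map $\tau$ is a branched covering: each point of $Y$ has a disc neighbourhood such that, on every component of its preimage, $\tau$ is equivalent to a power map of the unit disc.*

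*Proof.* It suffices to prove this for $\Pi|_{\ell_1\cap F}$. Near $e_3$ this is a power map. Let $O$ be a smaller disc about $e_3$. It is enough to find $r>0$ such that every $p\in(\ell_1\cap F)\setminus O$ lies on an inverse branch defined on the disc of radius $r$ about $\Pi(p)$.

Removing small neighbourhoods of the sources gives a compact forward-invariant set $M\subset\mathbb P^2\setminus S$ containing $\ell_1$. For $p\in M$, let $\mathsf D_p(\epsilon)$ be the disc of radius $\epsilon$ in the line through $p$ orthogonal to the leaf. Its coordinate is normalized at $p$ by the metric of (I2).

By compactness, the holonomies from $\Phi^1(p)$ back to $p$ are defined on discs of uniform radius and have uniformly bounded second derivatives. If the orbit segment avoids $U_B$, the derivative at the centre has modulus at most $e^{-\kappa}$. So for some small $\epsilon$, all these contracting holonomies send $\mathsf D_{\Phi^1(p)}(\epsilon)$ into $\mathsf D_p(\epsilon)$. We also take $\epsilon$ so small that $\mathsf D_p(\epsilon)$ projects along plaques into $\ell_1$ for all $p\in\ell_1\setminus O$.

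Given $p\in(\ell_1\cap F)\setminus O$, let $m$ be the integer part of the first time its orbit meets $U_B$. Then $p'=\Phi^m(p)$ lies in the fixed compact subset $M\cap\Phi^{[-1,0]}(U_B)$ of $F$. Hence $\Pi$ has an inverse branch through $p'$, with values in $\mathsf D_{p'}(\epsilon)$, on a disc of uniform radius $r$. Compose it with the $m$ backward holonomies and the projection to $\ell_1$. ∎

Call the components of the preimages of the cells of $Y$ the *vertices*, *edges* and *faces* of $\Omega$. We will use three consequences of Lemma 2.

* The closure in $\hat{\mathbb C}$ of a face lies in $\Omega$ and is mapped homeomorphically onto a closed face of $Y$. So each face is a Jordan domain with three edges and three distinct vertices.
* At a vertex of local degree $k$, exactly $2k$ edges meet, at angles $\pi/k$.
* Real points of $\Omega$ lie on edges or are vertices. An edge containing a real point is entirely real, since conjugation preserves it and $\tau$ is injective on it.

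## 3. Global holonomy maps

### 3.1. A real differential equation

Put $q_i=-u_i/u_{i+1}$, so that $q_1q_2q_3=-1$ and $\sigma$ permutes the $q_i$ cyclically. Write
$$q=q_1=-\frac{y^n}{xz^d},\qquad v=q_2=-\frac{z^n}{yx^d}.$$
The map $(q,v):\mathbb P^2\setminus\Delta\to(\mathbb C^*)^2$ is $\Gamma$-invariant and has degree $n^2-d=N$. It is therefore the quotient by $\Gamma$. Direct substitution gives
$$P_1=-q^d/v,\qquad P_2=qv^n,\qquad P_3=(-1)^nq^{-n}v^{-d}. \tag{3.1}$$

Since $V(\log z_i)=u_i$, we have
$$V(\log q)=u_2\,(n+q+d/v),\qquad V(\log v)=u_2\,(qd-1-n/v).$$
So the foliation is given by
$$q\,v'(q)=v\,\frac{(qd-1)v-n}{(q+n)v+d}. \tag{3.2}$$
We solve this equation for **real $q>0$** and complex $v$.

The following substitutions, with $s>0$, make (3.2) regular at $s=0$ whenever the new unknown has a nonzero value there.

| End | Substitution | Equation | Coordinate |
|---|---|---|---|
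| $\ell_1$ | $q=1/s,\ v=-1/(bs^d)$ | $b'=-\dfrac{Nb(1-bs^d)}{1+ns-bs^nd}$ | $P_1=b$ |
| $\ell_2$ | $q=s^n,\ v=a/s$ | $a'=\dfrac{Na(as^d-1)}{(n+s^n)a+sd}$ | $P_2=a^n$ |
| $\ell_3$ | $q=s^{-d},\ v=cs^n$ | $c'=-\dfrac{Nc^2(1+s^d)}{d+cs+ncs^n}$ | $P_3=(-1)^nc^{-d}$ |

In the row for $\ell_i$, as $s\to0$, the function $P_i$ has a nonzero limit and $P_{i+1}\to\infty$. Hence each lift of the solution to $\mathbb P^2$ converges to a point of $\ell_i$ that is not a coordinate point. This point is regular, so it lies on the same leaf as the lifted path.

Let $D=\mathbb C\setminus(-\infty,0]$ and let $\mathbb H$ be the upper half-plane. Fractional powers are principal.

**Lemma 3.** *Fix $q_0>0$. For $v_0\in D$, the solution of (3.2) with $v(q_0)=v_0$ exists on $(0,q_0]$ and stays in $D$. The limit*
$$A(v_0)=\lim_{q\to0}q^{1/n}v(q)$$
*exists and defines a univalent map $A:D\to D$. This map commutes with conjugation, preserves $\mathbb H$, and tends to $+\infty$ as $v_0\to+\infty$.*

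*Proof.* Use the time $t=-\log q$. Equation (3.2) becomes
$$(\log v)^{\displaystyle\cdot}=\frac1n-\frac{Nq}{n(q+n)}+\frac{N(1+q)}{(q+n)\big((q+n)v+d\big)}. \tag{3.3}$$
Write $v=re^{\mathrm i\theta}$ and $\mu=N(1+q)/|(q+n)v+d|^2$. The last term of (3.3) equals $\mu\,(\bar v+d/(q+n))$. Since $N<n^2$, we get
$$\dot\theta=-\mu r\sin\theta,\qquad (\log r)^{\displaystyle\cdot}\ge \frac1n-q+\mu r\cos\theta .$$

By symmetry, assume that initially $0\le\theta\le\theta_0<\pi$. This condition persists. In that sector $|(q+n)v+d|$ is bounded below by a positive multiple of $1+r$. So the right side of (3.3) is bounded, and the solution exists for all later $t$.

Choose $K\ge0$ with $\cos\theta+K\sin\theta\ge0$ on $[0,\theta_0]$. The derivative of $\log r-K\theta$ is at least $1/n-q$. Integrating gives
$$q^{1/n}|v(q)|\ge e^{-q_0-K\pi}\,q_0^{1/n}|v_0| . \tag{3.4}$$
By (3.3) and (3.4), the $t$-derivative of $\log(q^{1/n}v)$ is $O(e^{-t/n})$, locally uniformly in $v_0$. Thus $A$ exists, is holomorphic and nonzero, and satisfies $0\le\arg A\le\theta_0$.

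The value $A(v_0)$ is $a(0)$ in the $\ell_2$ row, so it determines the solution. Hence $A$ is injective. It commutes with conjugation, so it sends nonreal points to nonreal points. The last assertion follows from (3.4). ∎

We apply the lemma to two families of solutions.

* For $P\in-D=\mathbb C\setminus[0,\infty)$, start at $\ell_1$ with $b(0)=P$. Then $v\in D$ for large $q$. Let $\alpha(P)=\lim_{q\to0}q^{1/n}v$. Call this solution the *$\alpha$-path* of $P$.
* For $c\in D$, start at $\ell_3$ with initial value $c$. Let $\beta(c)=\lim_{q\to0}q^{1/n}v$. Call this solution the *$\beta$-path* of $c$.

The maps $\alpha:-D\to D$ and $\beta:D\to D$ are univalent, commute with conjugation, and preserve $\mathbb H$. Moreover,
$$\alpha(P)\to+\infty\quad\text{as }P\to0^- . \tag{3.5}$$
Indeed, $b\equiv0$ is a regular solution of the $\ell_1$ equation for $0\le s\le1$. So $v(1)\to+\infty$ as $P\to0^-$, and Lemma 3 applies.

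Put
$$f=\alpha^n,\qquad \psi=\beta^n,$$
where the exponents denote ordinary powers. A lifted $\alpha$-path joins a point of $\ell_1$ with $P_1=P$ to a point of $\ell_2$ with $P_2=f(P)$. A lifted $\beta$-path joins a point of $\ell_2$ with $P_2=\psi(c)$ to a point of $\ell_3$ with $P_3=(-1)^nc^{-d}$.

### 3.2. The functional equation

**Proposition 4.** *We have $|\arg\beta|<\pi/n$ on $D$. Hence $\psi:D\to D$ is univalent and preserves $\mathbb H$. Moreover,*
$$\alpha(\psi(c))=-c^{-d/n}\qquad(c\in\mathbb H). \tag{3.6}$$

*Proof.* First let $c>0$, so that $v>0$ along the $\beta$-path. Put $R(q)=(qd-1)v-n$. Then $R\to-n$ as $q\to\infty$. At a zero of $R$ we would have $v'=0$ and $R'=vd>0$, which is impossible at the largest zero. So $R<0$ everywhere, and $v$ decreases from $+\infty$ to $0$ with nonzero derivative.

We may therefore parametrize the same path by $q_2=v$. By cyclic symmetry, $q_3=-1/(qv)$ solves (3.2) as a function of $q_2$. The denominator along this new solution is
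$$(q_2+n)q_3+d=R/(qv)\ne0 .$$
Its end values, in the first two rows of the table, are
$$\lim_{q_2\to\infty}\big(-q_2^d/q_3\big)=\lim_{q\to0}qv^n=\psi(c),\qquad \lim_{q_2\to0}q_2^{1/n}q_3=-c^{-d/n}.$$

The equation is regular along the whole new solution, including both ends. Hence, for $P$ near $\psi(1)$, the solution with $b(0)=P$ reaches $\ell_2$ with an end value $\tilde\alpha(P)$ that is holomorphic in $P$. By definition, $\tilde\alpha=\alpha$ at points of $\mathbb H$. We have just shown that $\tilde\alpha(\psi(c))=-c^{-d/n}$ for real $c$ near $1$, and hence for complex $c$ near $1$. So (3.6) holds on a small upper half-disc centred at $1$.

Let $O$ be the component of $\{c\in\mathbb H:\arg\beta(c)<\pi/n\}$ containing this half-disc. On $O$ we have $\psi(c)\in\mathbb H$, and (3.6) holds by analytic continuation. At a boundary point $c\in\mathbb H$ of $O$ we would have $\psi(c)<0$, hence $\alpha(\psi(c))>0$. By continuity this contradicts $-c^{-d/n}\in\mathbb H$. Thus $O=\mathbb H$, and the remaining claims follow by symmetry. ∎

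## 4. The Julia set on a coordinate line

Put $U=\psi(D)$. A star denotes the complex conjugate of a set.

**Proposition 5.** *There is a face $T\subset\mathbb H$ with vertices $0$, $\infty$ and some $C>0$. Its edges are $E_1=(-\infty,0)$, $E_2=(C,\infty)$, and an arc $E_3\subset\mathbb H$ from $0$ to $C$. Moreover,*
$$\hat{\mathbb C}\setminus U=\overline T\cup\overline{T^*}.$$
*In particular, $U$ is bounded and $\Lambda\subset U$.*

*Proof.* **Step 1: $E_1$ is an edge.** Let $P<0$. Along its $\alpha$-path we have $q,v>0$. Lift the path to the unit sphere of $\mathbb C^3$. By (2.1), the function
$$G=V(H)/u_2=\lambda_2-q\lambda_1-\lambda_3/v$$
is real along it.

At the end $x\to0$ we have $q\lambda_1=O(|x|)$ and $1/v=O(|x|^d)$, so $G$ has a positive limit. At the end $y\to0$ we have $v\lambda_2=O(|y|)$ and $qv=O(|y|^d)$, so $vG$ has a negative limit. The path therefore meets $B\setminus\Delta$.

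Thus $P\in\Omega$ and $P$ is not a vertex. Since $0$ and $\infty$ are vertices, $E_1$ is an edge.

**Step 2: the face $T$.** The local degree of $\tau$ at $\infty$ is one. So exactly two edges end there, namely $E_1$ and a real edge $E_2=(C,\infty)$. The two faces at $\infty$ are some $T\subset\mathbb H$ and $T^*$, and they lie over different faces of $Y$.

The vertices of $T$ are distinct, so $C>0$. The third edge $E_3$ makes the angle $\pi/n$ with $E_1$ at $0$. It is therefore not real, and so it lies in $\mathbb H$. It cuts $\mathbb H$ into $T$ and a bounded Jordan domain $U^+$ with boundary $E_3\cup[0,C]$.

**Step 3: $f$ rotates $T$.** The two ends of a lifted $\alpha$-path lie on one leaf. So (2.2) gives, for $P\in-D$,
$$P\in\Omega\iff f(P)\in\Omega,\qquad\text{and then}\quad \tau(f(P))=\rho^{-1}\tau(P). \tag{4.1}$$
Hence $f(T)$ is a face lying over $\tau(T)$. By (3.5) its closure contains $\infty$, so $f(T)=T$.

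By (4.1), $f|_T$ extends to a homeomorphism of $\overline T$ that permutes the vertices as $0\mapsto\infty\mapsto C\mapsto0$. In particular, $f(E_3)=E_1$.

On $T$, both $\alpha$ and $\alpha^n$ take values in $\mathbb H$, and $\alpha>0$ on $E_1$. It follows that $0<\arg\alpha<\pi/n$ on $T$, and that $\alpha(E_3)$ is the entire ray of argument $\pi/n$.

**Step 4: identification of $U$.** Since $\alpha$ is injective, $\arg\alpha\neq\pi/n$ on $U^+$. By (3.6) and injectivity,
$$\psi(\mathbb H)=\{P\in\mathbb H:\arg\alpha(P)>\pi/n\}.$$
This is a nonempty open and closed subset of $U^+$, so it equals $U^+$.

By Carathéodory's theorem, $\psi|_{\mathbb H}$ extends to a homeomorphism of the closures in $\hat{\mathbb C}$. Its inverse $(-\alpha)^{-n/d}$ sends $E_3$ onto the negative axis. Hence $\psi$ sends the positive axis onto $(0,C)$. It is increasing there because it preserves $\mathbb H$, so
$$\psi(0)=0,\qquad\psi(\infty)=C. \tag{4.2}$$
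Thus $U=U^+\cup(0,C)\cup(U^+)^*$, as required. ∎

Extend $f$ to $U$ by
$$f(\psi(c))=(-1)^nc^{-d}.$$
By (3.6), this agrees with $\alpha^n$ off the real axis. The $\beta$-paths show that (4.1) holds on all of $U$.

The inverse branches of $f|_U$ over $D$ are the $d$ maps
$$\phi_k(P)=\psi\big(e^{\mathrm i\pi(2k-n)/d}\,P^{-1/d}\big),\qquad k=1,\dots,d. \tag{4.3}$$
They are univalent on $D$ and have disjoint images in $U\subset D$. For a word $w=k_0\dots k_{m-1}$, write $\phi_w=\phi_{k_0}\circ\dots\circ\phi_{k_{m-1}}$.

**Proposition 6.** *The diameters of the sets $\phi_w(D)$ tend to zero exponentially in $|w|$. The set $\Lambda$ is a Cantor set, on which $f$ is uniformly expanding and conjugate to the full shift on $d$ symbols. For every compact $K\subset D$,*
$$\sum_w\ \sup_K|\phi_w'|^2<\infty . \tag{4.4}$$

*Proof.* Since $T\cap U=\emptyset$, the sets $\phi_w(T)$ are pairwise disjoint. For $w\neq\emptyset$ they lie in the bounded set $U$. By Koebe's distortion theorem, $\sup_K|\phi_w'|^2$ is at most a constant times the area of $\phi_w(T)$. This proves (4.4).

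By (4.1), these sets are infinitely many distinct faces. So $\tau$ is not a rational map, and $\Lambda\ne\emptyset$. Proposition 5 and (4.1) give
$$\Lambda=\phi_1(\Lambda)\sqcup\dots\sqcup\phi_d(\Lambda). \tag{4.5}$$

Each $\phi_k$ strictly contracts the hyperbolic metric of $D$. A closed hyperbolic neighbourhood of $\Lambda$ of any fixed radius is compact and is mapped into itself. The contraction is uniform on it. Hence the diameter of $\phi_w(K)$ decays exponentially for each compact $K\subset D$.

Since $U$ is bounded, (4.2) and (4.3) show that the closure of $\phi_k(U)$ lies in $\overline U\setminus\{0\}\subset D$. So $\phi_w(D)$ is relatively compact in $D$ when $|w|=2$, and the claim about diameters follows. Together with (4.5), it gives the coding of $\Lambda$ by the full shift. ∎

## 5. Proof of Theorem B

### 5.1. The subshift

Let $\omega=e^{2\pi\mathrm i/N}$. For $i\in\mathbb Z/3$ and $j\in\mathbb Z/N$, define the *sector*
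$$\Sigma_{i,j}=\{\xi_i=\omega^jP^{1/N}:P\in D\}\subset\ell_i .$$
Each of these $3N$ sectors has the coordinate $P\in D$ and meets $J$ in a copy of $\Lambda$. These copies make up $\hat\Lambda$. The group $\langle\Gamma,\sigma\rangle$ permutes the sectors simply transitively and preserves the coordinate $P$.

A point of $\ell_2$ with $P_2=\psi(c)$ is the end of exactly one lift of the $\beta$-path of $c$. Let $\hat f$ send it to the other end, which lies on $\ell_3$. Extend $\hat f$ to the other two lines using $\sigma$. Then $\hat f$ is a holonomy map, and in the coordinate $P$ it is $f|_U$.

We compute its action on sectors. Along a lifted $\beta$-path, (3.1) gives $\xi_2=\omega^jq^{1/N}v^{n/N}$ with $j$ constant. Since $|\arg\beta|<\pi/n$, the end on $\ell_2$ lies in $\Sigma_{2,j}$. From $v=(-1)^n\xi_2^n\xi_3$ we get
$$\xi_3=(-1)^n\omega^{-nj}\,(q^{n/d}v)^{-d/N}\longrightarrow(-1)^n\omega^{-nj}c^{-d/N}\qquad(q\to\infty).$$
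For $c=e^{\mathrm i\pi(2k-n)/d}P^{-1/d}$, this limit is $\omega^{j_0-nj-k}P^{1/N}$. So $\hat f$ maps the piece $\phi_k(D)$ of $\Sigma_{i,j}$ onto $\Sigma_{i+1,\,j_0-nj-k}$. With Proposition 6, this gives the conjugacy in part 1.

Modulo $N$ we have $-n\equiv d^2$, $d^3\equiv1$ and $1-n+n^2\equiv0$. Hence three steps add to $j$ the quantity
$$t(k_0,k_1,k_2)=n^2(j_0-k_0)-n(j_0-k_1)+(j_0-k_2).$$
Since $t(1,1,2)\equiv-1$, the subshift is irreducible.

### 5.2. There is no other holonomy

We first describe the triangulation of $\Omega$. The set $Q=D\setminus\bigcup_k\phi_k(D)$ consists of the faces $T$ and $T^*$, the vertex $C$, the edge $E_2$, and $n$ edges from $0$ to $C$. These last are $E_3$, $E_3^*$, and the $d-1$ components of $U\cap f^{-1}(E_1)$. By Proposition 6,
$$D\setminus\Lambda=\bigsqcup_w\phi_w(Q),$$
and each $\phi_w$ maps cells to cells by (4.1).

The vertices are therefore $0$, $\infty$ and the points $C_w=\phi_w(C)$. Arrange them in a rooted tree: the parent of $C_{wk}$ is $C_w$, the parent of $C$ is $0$, and the parent of $0$ is $\infty$.

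By (4.2), $\phi_k$ has the limits $\phi_k(0)=C$ and $\phi_k(\infty)=0$. By induction, $C_w$ is joined to its parent by $n$ edges, and to its grandparent by the single edge $\phi_w(E_2)$. There are no other edges in $D$. Call two distinct edges *parallel* if they have the same endpoints. We have shown:

$(\ast)$ *The edges in $D$ with no parallel edge are exactly the edges $\phi_w(E_2)$.*

Now let $\hat h$ be a holonomy germ between two points of $\hat\Lambda$. In the coordinate $P$, it is a biholomorphism $h$ from a neighbourhood of some $P_0\in\Lambda$ to a neighbourhood of $h(P_0)\in\Lambda$. By (2.2), $\tau\circ h=\rho^e\circ\tau$ for some $e$. So $h$ and $h^{-1}$ send the edges contained in their domains to edges.

Only finitely many edges have diameter above a given positive bound, and their closures miss $\Lambda$. Hence an edge with an endpoint close to $h(P_0)$ lies entirely close to $h(P_0)$.

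Let $w$ be a long initial word of the code of $P_0$, so that $\phi_w(D)$ is small and lies in the domain of $h$. The edge $h(\phi_w(E_2))$ has no parallel edge, since $h^{-1}$ would carry one to an edge parallel to $\phi_w(E_2)$. By $(\ast)$, it equals $\phi_{w'}(E_2)$ for some word $w'$.

The map $\phi_{w'}^{-1}\circ h\circ\phi_w$ preserves $E_2$ and covers a power of $\rho$. That power preserves an edge of $Y$, so it is the identity. Thus $h\circ\phi_w=\phi_{w'}$ on $E_2$, and hence on $D$.

With $m=|w|$ and $m'=|w'|$, it follows that
$$\hat f^{m'}\circ\hat h=\gamma\circ\hat f^{m}\qquad\text{for some }\gamma\in\langle\Gamma,\sigma\rangle .$$
Holonomy preserves $\Pi$, so $\gamma$ is the identity on an open subset of $B$, hence on $B$. It then fixes each $e_i$ and so belongs to $\Gamma$. Since $\Gamma$ acts faithfully on $B$, we get $\gamma=1$. Together with Lemma 1, this proves part 2.

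### 5.3. Cycles

Leaves in $F$ are simply connected. By part 2 and expansion, a leaf in $J$ has nontrivial holonomy exactly when its grand orbit contains a cycle. A grand orbit contains at most one cycle.

By orthogonality of characters, the number of fixed points of $\hat f^{3m}$ in $\hat\Lambda$ is
$$3\sum_{\zeta^N=1}\Big(\sum_{k_0,k_1,k_2}\zeta^{2t(k_0,k_1,k_2)}\Big)^m .$$
For $\zeta=1$ the inner sum is $d^3$. For $\zeta\ne1$ it is
$$\prod_{r=0}^2\ \sum_{k=1}^d\zeta^{d^r(n-2k)}=\prod_{r=0}^2\frac{\zeta^{d^{r+1}}-\zeta^{-d^{r+1}}}{\zeta^{d^r}-\zeta^{-d^r}}=1 .$$
The total is $3(d^{3m}+N-1)$. This proves part 3. ∎

## 6. Proof of Theorem A

Proposition 6 and irreducibility give the following fact.

$(\ast\ast)$ *Let $\Sigma$ be a sector. Every neighbourhood in $\Delta$ of a point of $\hat\Lambda$ contains a piece that an iterate of $\hat f$ maps bijectively onto $\Sigma$.*

**Part 1.** By Lemma 1 and Proposition 6, $J$ is transversely a Cantor set at every regular point. The same is then true of $\Theta(J)$.

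Use $\Theta$ to pull back the transverse complex structure of $\mathcal F$ to the sectors. All holonomy maps remain holomorphic. The germ of $J(\mathcal F)$ on any holomorphic transversal is conformally equivalent to a germ of $\hat\Lambda$ in this structure.

Each sector is simply connected and embeds holomorphically as a proper subset of another. So each is conformally a disc, and we identify it with the unit disc. The inverse branches of $\hat f$ are univalent and have disjoint images. As in Proposition 6, they preserve a compact hyperbolic neighbourhood $K$ of $\hat\Lambda$ and contract uniformly on it.

Put $Z_m(s)=\sum_\phi\sup_K|\phi'|^s$, summed over the $3Nd^m$ inverse branches of $\hat f^m$. This sequence is submultiplicative in $m$. Bowen's formula for a finite irreducible conformal system with disjoint images [R, MU] states that $\delta=\dim_H\hat\Lambda$ is the unique zero of the continuous, strictly decreasing function
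$$\mathcal P(s)=\lim_m\tfrac1m\log Z_m(s)=\inf_m\tfrac1m\log Z_m(s).$$

We have $\mathcal P(0)=\log d>0$. The images of the $3N$ copies of $T$ under all branches are pairwise disjoint. So the Koebe argument for (4.4) gives $\sum_mZ_m(2)<\infty$. Some $Z_m(2)$ is therefore less than $1$, and $\mathcal P(2)<0$. Thus $0<\delta<2$.

By $(\ast\ast)$, every nonempty open part of $\hat\Lambda$ has dimension $\delta$. Fubini's theorem in flow boxes shows that $J(\mathcal F)$ has measure zero.

**Part 2.** The statement is topological, so we may take $\mathcal F=\mathcal J_d$.

Every leaf $L$ meets a sector. For $L\subset J$ this follows from Lemma 1. For $L\subset F$ it follows from $\tau(\Omega\cap D)=Y$. That equality holds because $\tau(Q)$ contains both faces, an edge and a vertex, and $\tau\circ\phi_k=\rho\circ\tau$.

By $(\ast\ast)$, $\overline L$ contains $\hat\Lambda$, and hence its saturation $J\setminus S$. Each point of $S$ lies in the closure of a separatrix. That separatrix has nontrivial holonomy, so it lies in $J$. Thus $\overline L\supset J$. Finally, $J$ is closed, and leaves in $F$ are closed in $F$ by (I1). So $\overline L=L\cup J$.

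**Part 3.** The conjugacy exists by (I3). Let $F'$ be the Fatou set of $\mathcal F$. Its leaves are the fibres of a submersion onto a compact curve, so no point of $F'$ lies in the closure of every leaf. By part 2, $F'\subset\Theta(F)$.

The leaf space of $\Theta(F)$ is homeomorphic to the connected surface $B$. The image of $F'$ in it is nonempty, open and compact. Hence $F'=\Theta(F)$. ∎

## 7. Proof of Theorem C(2)

The proof follows the familiar principle from Kleinian groups that a limit set of zero area carries no deformations.

Represent foliations of degree $d$ by divergence-free homogeneous fields up to scale [AD, Lemma 4.1]. They form an open subset of a projective space of dimension $d^2+4d+2$.

For $\mathcal F$ near $\mathcal J_d$, the fixed surface $B$ is transverse to $\mathcal F$ and inherits a complex structure. By (I3), sliding along plaques identifies it with the Fatou quotient of $\mathcal F$. This defines $\operatorname{Per}$. The same sliding shows that $\operatorname{Per}$ is constant on local projective orbits.

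Near each point of $B$, choose a submersive local first integral $\chi_{\mathcal F}$ depending holomorphically on $\mathcal F$. The Beltrami coefficient of $\chi_{\mathcal F}|_B$ is holomorphic in $\mathcal F$, so $\operatorname{Per}$ is holomorphic.

Suppose that the deformation $V+s\dot V$ is in the kernel of the differential of $\operatorname{Per}$. We show that it is tangent to the orbit. Let $X+s\dot X$ be the induced field in an affine chart, and let $\chi+s\dot\chi+\cdots$ be the local first integral. Then $X(\dot\chi)=-\dot X(\chi)$. Consider the equation
$$\nabla_X\nu=[\dot X] \tag{7.1}$$
for a section $\nu$ of $\mathcal N$, where $\nabla$ is the Bott connection. It does not depend on the chart. In a flow box it reads $X(d\chi(\nu))=\dot X(\chi)$.

**Step 1: a holomorphic solution on $F$.** In the coordinate $\chi$ on $B$, the infinitesimal Beltrami coefficient is $\bar\partial(\dot\chi|_B)$. By assumption it equals $\bar\partial\nu_0$ for a smooth section $\nu_0$ of $TB\cong\mathcal N|_B$. So locally on $B$,
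$$\dot\chi-d\chi(\nu_0)=h(\chi)$$
with $h$ holomorphic. The formula $d\chi(\nu)=h(\chi)-\dot\chi$ then defines a local holomorphic solution of (7.1) equal to $-\nu_0$ on $B$.

The leaves in $F$ are simply connected and meet $B$ once. So (7.1) has a unique solution $\nu$ on $F$ with $\nu|_B=-\nu_0$. It is holomorphic near $B$, and hence on all of $F$ by holomorphic dependence on initial conditions.

**Step 2: extension across $J$.** On a sector $\Sigma$, write $\nu=\nu_\Sigma(P)\,\partial_P$, with $\nu_\Sigma$ holomorphic on $D\setminus\Lambda$. Let $\Sigma_w$ be the sector onto which $\hat f^{|w|}$ maps the piece $\phi_w(D)$ of $\Sigma$.

Solve (7.1) along the corresponding leafwise paths, with zero initial data on $\Sigma_w$. This gives a vector field that is holomorphic on all of $\phi_w(D)$. Two solutions of (7.1) differ by a parallel section, so this field equals $\nu_\Sigma-(\phi_w)_*\nu_{\Sigma_w}$ off $\Lambda$.

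Let $\gamma\subset D$ be a smooth Jordan curve surrounding $\Lambda$, and let $P_0\notin\Lambda$ lie inside it. For large $m$, the pieces $\phi_w(D)$ with $|w|=m$ stay a fixed distance from $P_0$. Apply Cauchy's formula to the cycle $\gamma-\sum_{|w|=m}\phi_w(\gamma)$. The holomorphic corrections integrate to zero, and we obtain
$$2\pi\mathrm i\,\nu_\Sigma(P_0)=\int_\gamma\frac{\nu_\Sigma(P)}{P-P_0}\,dP-\sum_{|w|=m}\int_\gamma\frac{\phi_w'(P)^2\,\nu_{\Sigma_w}(P)}{\phi_w(P)-P_0}\,dP .$$
By (4.4), the sum tends to $0$ as $m\to\infty$. So $\nu_\Sigma$ extends holomorphically across $\Lambda$.

Every point of $J\setminus S$ is joined to a sector by a leafwise path. Solving (7.1) along nearby paths extends $\nu$ holomorphically to a neighbourhood of that point. These extensions agree because $F$ is dense. Thus $\nu$ is a holomorphic solution of (7.1) on $\mathbb P^2\setminus S$.

**Step 3: the deformation is trivial.** Let $\mathcal R$ be the radial field. The form $\vartheta=\det(\mathcal R,V,\cdot)$ identifies $\mathcal N$ with $\mathcal O(d+2)$. It is $V$-invariant because $\operatorname{div}V=0$ [G, §6.2]. By Hartogs' theorem, $\vartheta(\nu)$ is a homogeneous polynomial $\Psi$ of degree $d+2$, and (7.1) becomes
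$$V(\Psi)=\det(\mathcal R,V,\dot V).$$
Over a point of $S$ we have $V=\lambda\mathcal R$ with $\lambda\ne0$. There the equation reads $(d+2)\lambda\Psi=0$. So $\Psi$ vanishes on $S$.

The singularities are nondegenerate, so we have the exact sequence
$$0\to\mathcal O(1-d)\to T\mathbb P^2\to\mathcal I_S(d+2)\to0 .$$
Since $H^1(\mathbb P^2,\mathcal O(1-d))=0$, the section $\nu$ is the normal part of a global holomorphic vector field $Z$.

By (7.1), the section of $T\mathbb P^2(d-1)$ defined by $\dot V-[V,Z]$ is everywhere proportional to the one defined by $V$. The ratio is holomorphic on $\mathbb P^2\setminus S$, hence constant. So the deformation is tangent to the $\mathrm{PGL}_3$-orbit.

**Step 4: dimensions.** A vector field preserving $\mathcal J_d$ vanishes on $S$. The zeros of a nonzero vector field on $\mathbb P^2$ lie in the union of a line and a point. A line contains at most $n$ of the points $[1:\zeta:\zeta^{-d}]$, and $N>n+1$. So no nonzero vector field preserves $\mathcal J_d$, and its orbit has dimension $8$.

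By Steps 1–3, $\operatorname{Per}$ embeds a small transverse slice, which has dimension $d^2+4d-6$. The codimension of the image is
$$3g-3-(d^2+4d-6)=\tfrac12(d-2)(d-3).\qquad∎$$

## References

[AD] A. Alvarez and B. Deroin, *Stabilité structurelle du feuilletage de Jouanolou de degré 2*, Publ. Math. IHÉS 141 (2025), 191–247.

[CF] C. Camacho and L. H. de Figueiredo, *The dynamics of the Jouanolou foliation on the complex projective 2-space*, Ergodic Theory Dynam. Systems 21 (2001), 757–766.

[CR] M. Corrêa and F. Reis, *Singularities in leaf closures on complex surfaces*, arXiv:2611.12402.

[De] B. Deroin, survey for the 2026 International Congress of Mathematicians, §4 (numbering as quoted in [G]).

[G] S. Gehlawat, *Structural stability of the Jouanolou foliations in every degree*, arXiv:2609.35597.

[J] J.-P. Jouanolou, *Équations de Pfaff algébriques*, Lecture Notes in Math. 708, Springer, 1979.

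[MU] R. D. Mauldin and M. Urbański, *Graph Directed Markov Systems*, Cambridge University Press, 2003.

[R] D. Ruelle, *Repellers for real analytic maps*, Ergodic Theory Dynam. Systems 2 (1982), 99–107.
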